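\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{On the genus of complete multipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a formula for the orientable genus of a complete multipartite graph with any number of parts of any sizes. It is evaluated by repeatedly replacing the two largest parts by their difference. For every such graph on $N\ge3$ vertices the formula is a lower bound with error $O(N)$. It is exact unless the process meets a tie or a graph with few vertices outside its largest part. In particular, for every $k$ it is exact for almost all complete $k$-partite graphs.
\end{abstract}

\section{Introduction}

All surfaces in this paper are closed and orientable; see \cite{MT} for background. The \emph{genus} $g(G)$ of a graph $G$ is the least number of handles of a surface in which $G$ embeds. If $G$ has $N$ vertices and $e$ edges, a 2-cell embedding with $f$ faces in a surface of genus $g$ satisfies $2-2g=N-e+f$. For a connected simple graph with $N\ge3$ this gives the \emph{Euler bound} $g(G)\ge\lceil(e-3N+6)/6\rceil$.

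Ringel and Youngs \cite{RY} proved that complete graphs attain the Euler bound, and Ringel \cite{R} proved that $g(K_{x,y})=\lceil(x-2)(y-2)/4\rceil$ for $x,y\ge2$. White \cite{W} conjectured that $g(K_{x,y,z})=g(K_{x,y+z})$ for $x\ge y\ge z$. Kurauskas \cite{Ku}, motivated by the design of road interchanges, confirmed this for $K_{n,n,1}$ with $n$ even, and Lv and Chen \cite{LC} treated odd $n$. Ellingham, Stephens and Zha \cite{ESZ} settled the non-orientable analogue and announced a large part of the orientable case, but the conjecture is still listed as open \cite{PM}. For four or more parts, exact values are known for special families. These include $K_{n,n,n,n}$ \cite{J}, $K_{t,n,n,n}$ with $t\ge2n$ \cite{ESc}, complete graphs minus a matching \cite{S}, and some of the graphs $K_n-K_m$ \cite{ESt,Ko}.

Let $G=K_{n_1,\dots,n_k}$, where $n_1\ge\dots\ge n_k$. Throughout, $A$ and $B$ are the two largest parts and $R=G-A-B$. We write
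\[
a=n_1,\qquad b=n_2,\qquad r=N-a-b,\qquad d=a-b.
\]
Let $G'$ be obtained from $G$ by replacing $A$ and $B$ by a single part of size $d$, which is omitted if $d=0$. This is one step of the differencing heuristic of Karmarkar and Karp \cite{KK} for number partitioning. Put $\sigma(G)=0$ if $k\le1$, and otherwise define
\[
\sigma(G)=\max\{0,\ \sigma(G')+b(a-r)\},\qquad
L(G)=\left\lceil\frac{2e-6N+12+\sigma(G)}{12}\right\rceil .
\]
Call $G$ \emph{$C$-tame} if $N-a\ge C$ and at least one of the following holds:
\begin{itemize}
\item[(T1)] $k\le4$ or $N\le2a+n_k$;
\item[(T2)] $N\ge2a+2b$;
\item[(T3)] $\sigma(G')+b(a-r)\le-CN$;
\item[(T4)] $a>b$ and $G'$ is $C$-tame.
\end{itemize}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that every complete multipartite graph $G$ with $k\ge2$ parts and $N\ge3$ vertices satisfies
\[
L(G)\le g(G)\le L(G)+CN,
\]
and $g(G)=L(G)$ whenever $G$ is $C$-tame.
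\end{theorem}

Nothing is assumed about the number of parts or the ratios of their sizes.

\begin{corollary}\label{cor}
Let $N-a\ge C$.
\begin{itemize}
\item[(a)] If the $2^k$ subset sums of $n_1,\dots,n_k$ differ pairwise by at least $C$, then $g(G)=L(G)$. For fixed $k$ this covers all but a proportion $O(1/N)$ of the complete $k$-partite graphs on $N$ vertices.
\item[(b)] If the two largest parts contain at most half of the vertices, then $G$ attains the Euler bound.
\item[(c)] If $k\le4$, then $g(G)=\max\{g(K_{n_1,\,n_2+n_3+n_4}),\,g(K_{n_1+n_4,\,n_2+n_3})\}$, where missing sizes are zero.
\end{itemize}
\end{corollary}

In general the genus exceeds both the Euler bound and the genus of every bipartite subgraph. For example, $K_{12n,9n,2n,2n,2n,2n}$ has genus $\lceil53n^2-29n/2+1\rceil$ for large $n$, while these two bounds are about $50n^2$ and $52.5n^2$.

We know of no earlier formula, even a conjectural one, for arbitrary part sizes. The closest general result is by Jing and Mohar \cite{JM}. Extending work on random graphs \cite{AG,RT}, they determine the genus of a dense graph up to $o(N^2)$ from a linear program for triangle packings.

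Our proof follows the recursion. From an optimal embedding of $G'$ we keep some triangles and arcs inside $R$, and we complete these to an embedding of $G$. The completion uses the nibble and a reserve of edges, as is usual in design theory, together with a theorem of Keevash \cite{Ke}. A system of octahedral trades then repairs the rotations.

Two things remain open. The constant $C$ is very large, so small graphs are not covered; in particular we obtain White's conjecture only for $y+z\ge C$. Ties can really cost a linear term (Section~\ref{few}), and we do not determine this term in general.

\section{Packings and covers}

Multigraphs have no loops. Each edge gives two opposite \emph{arcs}. A \emph{triangle} is a directed 3-cycle, and a \emph{packing} is a set of arc-disjoint triangles. An edge is \emph{free} if neither of its arcs is covered by the packing.

The \emph{link} of a vertex $v$ is a digraph whose nodes are the edges at $v$. It has an arrow, called a \emph{corner}, from $e_1$ to $e_2$ if a triangle of the packing enters $v$ along $e_1$ and leaves along $e_2$. Its components are paths and cycles. A path starts at an edge whose arc out of $v$ is uncovered, and ends at an edge whose arc into $v$ is uncovered. The packing is \emph{open at $v$} if the link has no cycle, and \emph{open} if this holds everywhere. A new corner cannot close a cycle if one of its edges was free.

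If a packing covers all arcs, its triangles glue to an orientable surface with one vertex for each link cycle. By Euler's formula, the number of edges then determines the parity of the total number of link cycles.

A \emph{scheme} for $G$ with \emph{surplus} $s$ and \emph{root} $v_0$ is obtained as follows. Add $\lfloor s/2\rfloor$ \emph{virtual} edges to $G$ and, if $s$ is odd, delete one edge of $G$. Then cover all arcs by a packing in which every link is a single cycle, except that the link of $v_0$ may have two cycles. Counting arcs gives $s\equiv e\pmod3$. The scheme is \emph{proper} if no triangle has two virtual edges.

\begin{lemma}\label{genus}
If $N-a\ge2$ and $G$ has a scheme of even surplus $s$, then $g(G)\le\lceil(2e-6N+12+s)/12\rceil$.
\end{lemma}

\begin{proof}
The surface is connected, since $G-v_0$ is. If the root has one link cycle, the genus is $(2e-6N+12+s)/12$. Otherwise it is smaller by $1/2$, and one more handle lets us identify the two copies of the root.
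\end{proof}

Now let $R$ be any complete multipartite graph on $r$ vertices and let $d\ge0$. Put $m=r-d$ and let $n_v$ be the size of the part containing $v$. The \emph{demand} of $v$ is
\[
h_v=\deg_R(v)-d=m-n_v .
\]
A \emph{piece} is a triangle or a single arc. A \emph{$d$-cover} of $R$ is a set of arc-disjoint pieces whose triangles form an open packing, such that each $v$ lies in at least $h_v$ pieces. The number of pieces at $v$ is its \emph{load}, and $v$ is \emph{overloaded} if its load exceeds $h_v$. A cover with $\kappa$ pieces has \emph{cost} $3\kappa-\sum_vh_v$.

\begin{lemma}\label{extract}
If $G$ has a proper scheme of surplus $s$ with root in a part $X$, then $G-X$ has an $|X|$-cover of cost $s$.
\end{lemma}

\begin{proof}
Removing a virtual edge merges two triangles into a closed walk of length four. Regard the deleted edge, if there is one, as a closed walk of length two. The arcs of $G$ are now partitioned into closed walks.

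Give a corner of a walk at $v\notin X$ weight $1-j$, where $j$ of its two neighbours lie in $X$. The weights at $v$ sum to $\deg_G(v)-2|X|=h_v$, so it suffices to cover the corners of weight 1. Keep every triangle that avoids $X$. From a walk of length four with $0$, $1$ or $2$ visits to $X$ take respectively two opposite arcs, one arc avoiding $X$, or nothing. From the walk of length two take one arc if it avoids $X$. For a walk of length $3$, $4$ or $2$, three times its number of pieces exceeds its weight by $0$, $2$ or $1$ respectively. So the cost is $s$.

Suppose that the kept triangles close a cycle at some $v$. This cycle is the whole link of $v$ in the scheme, so $X=\{u\}$ and $uv$ is the deleted edge. Then $v$ is overloaded, and we replace one triangle at $v$ by its opposite arc.
\end{proof}

To go back from a cover to a scheme, we will complete the arc pieces to triangles with vertices of $B$. The next lemma supplies enough of them.

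\begin{lemma}\label{exchange}
Let $m\ge1$ and let all parts of $R$ have size at most $b$. Suppose that $R$ has a $d$-cover with at most $M$ pieces, where $3M\ge\sum_vh_v+b(m-b)$. Then it has such a cover in which
\begin{itemize}
\item[(i)] each piece at an overloaded vertex is an arc whose other end is not overloaded;
\item[(ii)] all loads are at most $m$, and loads within a part differ by at most one;
\item[(iii)] at least $b(m-b)$ pieces are arcs;
\item[(iv)] a vertex of load $l$ has at most $(l+1)/2$ arc pieces in each direction.
\end{itemize}
\end{lemma}

\begin{proof}
Among covers with at most $M$ pieces, minimise the number of triangles and then the number of pieces. Call the resulting covers \emph{minimal}, and fix one with the least sum of squared loads.

In a minimal cover an overloaded vertex $c$ lies in no triangle, since the triangle could be replaced by its opposite arc. Let an arc piece join $c$ to $u$. Then $u$ is not overloaded, or we could delete the piece. Also $u$ lies in no triangle, or we could delete the piece and replace the triangle by its two arcs at $u$. This proves (i).

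If some arc between $u$ and $c'$ is unused, we may use it in place of the piece joining $u$ and $c$. This \emph{shift} from $c$ to $c'$ gives a minimal cover in which $c'$ is overloaded. If $c,c'$ lie in one part and the load of $c$ is larger by at least two, then a shift from $c$ to $c'$ exists and lowers the sum of squares. So loads within a part differ by at most one.

Let $O_0$ be a non-empty set of overloaded vertices of positive load. Consider sequences of shifts that start in $O_0$, each shift starting where the previous one ended. Let $O\supseteq O_0$ be the set of vertices reached. Let $U$ be the set of vertices joined by a piece to a vertex of $O$ at a moment when the latter is reached. Neither set meets a triangle, and shifts alter only arcs between $O$ and $U$.

Suppose that $O\cap U=\emptyset$, and put $x=r-|O|\ge|U|$. Every piece at $O$ ends in $U$, and every arc between $U$ and $V(R)\setminus O$ is a piece. A vertex $u\in U$ has load $m-n_u$ and at least $x-n_u$ neighbours outside $O$. Hence $x\le m$. Since $m\le r$, the number of pieces joining $u$ to $O$ is at most
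$m-n_u-2\max(x-n_u,0)\le|O|-|x-n_u|$. Therefore
\begin{equation}\label{load}
\text{the total load of $O$ is at most }x\bigl(|O|-\max(x-b,0)\bigr)\le m|O|.
\end{equation}

If some loads exceed $m$, let $O_0$ consist of these vertices. By the choice of the cover all loads in $O$ are at least $m$, and they remain so during a sequence of shifts. So $O\cap U=\emptyset$ by (i), and (\ref{load}) gives a contradiction. This proves (ii).

For (iii) assume $m>b$. A part of size $n\ge m-b$ that meets no triangle carries at least $n(m-n)\ge b(m-b)$ arcs, so assume there is no such part. If there are no triangles at all, every load is at least $\max(b,m-b)$. The number of arcs is then at least $\frac m2\max(b,m-b)\ge b(m-b)$.

So suppose there is a triangle. Then there are exactly $M$ pieces, or we could replace it by two of its arcs. If no vertex is overloaded, the number of arcs is $3M-\sum h_v\ge b(m-b)$.

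Otherwise let $O_0$ be the set of all overloaded vertices. Each $u\in U$ is adjacent to some vertex $y$ of a triangle, and is joined to $y$ by pieces because $y\notin O\cup U$. If $u$ were in $O$, then $y$ would be in $U$. Thus $O\cap U=\emptyset$. Moreover $O$ is a union of parts. Indeed, a vertex $c'\notin O$ in the part of some $c\in O$ would be doubly joined to all neighbours of $c$ in $U$, and so would be overloaded. By our assumption, the parts in $O$ have size less than $m-b$, so all loads in $O$ exceed $b$. Now (\ref{load}) gives $x>b$ and $(x-b)|O|>x(x-b)$. Hence $|O|>b$, and $O$ carries at least $b(m-b)$ arcs.

Finally, reorient the arc pieces whose reverses are unused, so that their in- and out-degrees differ by at most one at each vertex. Every other arc piece at $v$ has its reverse in another piece at $v$. This gives (iv).
\end{proof}

\section{The lower bound and solutions for few parts}\label{few}

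\begin{lemma}\label{lower}
If $k\ge2$ and $N\ge3$, then $g(G)\ge L(G)$.
\end{lemma}

\begin{proof}
Suppose each part has a colour and a sign. Give an edge weight $-1$ or $2$ if its ends have the same colour and opposite or equal signs respectively. For different colours, use $1$ or $0$ respectively. If $uv$ has weight $-1$, the weights of $uw$ and $vw$ sum to 1 for every common neighbour $w$. So every triangle has non-negative weight.

The total weight can be made $-\sigma(G)$. Distinct colours and equal signs give total 0. Alternatively, take an assignment for $G'$. Give $A$ the colour and sign of the new part (any, if $d=0$), and give $B$ the same colour and the opposite sign. This changes the total by $br-ab$.

In a 2-cell embedding, let the \emph{excess} of a face of length $j$ be its weight plus $4(j-3)$. This is non-negative. The total excess is $E=-2\sigma(G)+8e-12f$, so Euler's formula gives
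\begin{equation}\label{excess}
12g=2e-6N+12+\sigma(G)+E/2 .
\end{equation}
\end{proof}

The linear error in Theorem~\ref{main} cannot be improved. Let $G$ have two parts of size $n\ge3$ and $n$ parts of size one, so that $\sigma(G)=0$. Use weight $-1$ between $A$ and $B$, weight $0$ inside $R$, and weight $1/2$ elsewhere. Each vertex of $R$ has at least two corners between an edge inside $R$ and an edge leaving $R$. A face with $j$ such corners has excess at least $j/2$. So $E\ge n$, and (\ref{excess}) gives $g(G)>L(G)+n/24-1$.

Put $q(x)=(\sum x_i)^2-4\sum x_i^2$, and let $q(G)$ be its value on the part sizes. Then $q(G')-q(G)=4b(a-r)$. If $\Lambda$ is the largest value of $q$ along $G,G',G'',\dots$, we get
\begin{equation}\label{closed}
4\sigma(G)=\Lambda-q(G),\qquad L(G)=\left\lceil\frac{3(N-4)^2+\Lambda}{48}\right\rceil .
\end{equation}

The process ends with one part of some size $x\ge0$. If $\Lambda=-3x^2$, then $L(G)$ is Ringel's value for a spanning bipartite subgraph with sides $(N\pm x)/2$. This is always so for $k\le4$. For $k\le3$ no step decreases $q$, and
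\begin{equation}\label{three}
\sigma(G)=n_1n_2+n_1n_3-2n_2n_3 .
\end{equation}
If $k=4$ and $n_1\ge n_2+n_3$, again no step decreases $q$, and $x=|n_1-n_2-n_3-n_4|$. Otherwise $x=|n_1+n_4-n_2-n_3|$. The corresponding cut contains at least two thirds of the edges, which is equivalent to $-3x^2\ge q(G)$.

\begin{lemma}\label{base}
If (T1) holds, then $R$ has a $d$-cover of cost at most $\sigma(G')$.
\end{lemma}

\begin{proof}
Here $m=N-2a$. If $m\le n_k$, the empty cover works, and its cost is $\sum_{j\ge3}n_j(n_j-m)$. The process starting at $G'$ subtracts $n_3,n_4,\dots$ in turn from $d$, and its steps contribute exactly these terms.

Otherwise $k=4$ and $d<n_3$. Take $n_3-d$ arcs at each vertex of the fourth part, spread evenly over the third part. This is a cover of cost $n_3n_4+n_3d-2dn_4$, which equals $\sigma(G')$ by (\ref{three}).
\end{proof}

\section{Completing a packing}

From now on, asymptotic notation refers to sequences with $N\to\infty$, and we pass to subsequences freely. We need two known results. The first is a special case of \cite[Theorem~1.2]{EGJ}.

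\begin{theorem}[Ehard, Glock and Joos]\label{nibble}
Let $\Delta\to\infty$. Consider a 3-uniform hypergraph with degrees at most $\Delta$, bounded codegrees and $\Delta^{O(1)}$ edges. Given $\Delta^{O(1)}$ sets $\mathcal E$ of at least $\Delta^{3/2}$ edges each, there is a matching containing $(1+o(1))|\mathcal E|/\Delta$ edges of every $\mathcal E$.
\end{theorem}

The second is \cite[Theorem~1.7]{Ke}. We apply it to several disjoint copies of the graph, so that any fixed ratio of class sizes is allowed.

\begin{theorem}[Keevash]\label{design}
For every $\delta>0$ there are $\ell$ and $\varepsilon>0$ such that the following holds for large $n$. Let a tripartite graph have classes $V_i$ with $\delta n\le|V_i|\le n$ and densities $d_{ij}\ge\delta$. Suppose that each vertex has equally many neighbours in the other two classes. Suppose also that any at most $\ell$ vertices outside $V_i$, lying in $V_{j_1},V_{j_2},\dots$, have $(1\pm\varepsilon)|V_i|d_{ij_1}d_{ij_2}\cdots$ common neighbours in $V_i$. Then the edges can be partitioned into copies of $K_3$.
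\end{theorem}

Our setting is a multigraph on $N$ vertices with bounded multiplicities and three disjoint \emph{classes} $V_1,V_2,V_3$ of size $\Omega(N)$. Let $V$ be their union. We are given a packing that is open on $V$ and covers all arcs at vertices outside $V$.

An arc is \emph{inner} if it lies inside a class, and \emph{forward} if it goes from $V_i$ to $V_{i+1}$, with indices modulo 3. The reverse of a forward arc is \emph{backward}. A \emph{crossing} triangle meets all three classes. A triangle with exactly one inner arc has exactly one forward arc; we call its third vertex the \emph{apex}. Let $\iota(v)$ be the number of uncovered forward arcs into $v$ minus the number out of $v$. Adding a crossing triangle does not change $\iota$.

A pair of vertices from different classes is \emph{clean} if it is joined by exactly one edge and that edge is free. Otherwise it is \emph{dirty}. We consider two situations.
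\begin{itemize}
\item[(a)] All triangles are \emph{allowed}. The number of uncovered arcs is divisible by 3, and each of $V_2,V_3$ contains $\Omega(N^2)$ of them.
\item[(b)] Each uncovered inner arc is \emph{labelled} by one of the other classes. The allowed triangles are the crossing ones and those consisting of an inner arc and an apex in its label. Each class labels either no arcs or $\Omega(N^2)$ arcs. The labels are \emph{balanced}: if we give all labelled arcs allowed apexes and subtract the resulting forward arcs, ignoring clashes, then $\iota$ sums to zero on every class and vanishes on each class that labels no arc.
\end{itemize}
Balance does not depend on the choice of apexes.

\begin{lemma}\label{complete}
Assume (a) or (b), and let each vertex lie in $o(N)$ dirty pairs. Suppose that the allowed triangles with uncovered arcs and no dirty pair have weights $\omega=\Theta(1/N)$ with two properties. Every arc has total weight at most $1+o(1)$, and at each vertex all but $o(N)$ uncovered arcs have total weight $1-o(1)$.

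Then, for large $N$ and any $v_0\in V$, the packing extends by allowed triangles to cover all arcs, with at most two link cycles at $v_0$ and exactly one at every other vertex of $V$.
\end{lemma}

\begin{proof}
Fix a small $\rho>0$ and then a large integer $t$. We write $\xi$ for various quantities that become arbitrarily small, given $\rho$, when $t$ and then $N$ are large. Implicit constants in bounds involving $\rho$ or $t$ depend on neither.

\emph{Switches and joins.}
A \emph{switch} is a copy of $K_{2,2,2}$, with two vertices in each class, whose forward arcs are covered by four triangles. There are two ways to cover them, and \emph{toggling} passes from one to the other. The two corners of a switch at a vertex form a \emph{pole}, and toggling exchanges their heads. Once all arcs are covered, this merges two link cycles if the corners lie on different cycles, and splits a cycle otherwise.

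Suppose one path in the link of $v$ ends at $vy_0$ and another starts at $vy_{j+1}$, where both edges leave the class of $v$. To \emph{join} the paths, take new vertices $y_1,\dots,y_j$, with $j\in\{2,3\}$, so that $y_0,\dots,y_{j+1}$ alternate between the other two classes. Add the triangles $y_i\to v\to y_{i+1}\to y_i$ for $0\le i\le j$. Away from $v$ this only prolongs paths or creates new ones.

We add a family of switches, or of joins, first with auxiliary new vertices. These have bounded degrees, since each serves as an end in at most one later join. We then map them one at a time to real vertices of the correct classes. Each time we take a least used vertex for which all required edges are unused and distinct. While only a small fraction of the edges at each vertex is used, more than half of the class is available. So no vertex is chosen more than a constant times the average, and the process succeeds.

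\emph{Blocks.}
Let $t_i=t|V_i|/N+O(1)$. In $K_{t_1,t_2,t_3}$ choose $\lfloor\rho t^2\rfloor$ forward and equally many backward triangles, all edge-disjoint, with $O(\rho t)$ at each vertex. Their arcs are \emph{reserved} and remain uncovered.

For each reserved arc and each of its ends $v$, add a switch through $v$. Call its pole at $v$ \emph{active} and its other five poles \emph{passive}. At every vertex $v$ make the following joins.
\begin{itemize}
\item Join one corner of each active pole to the path containing the corresponding reserved edge, keeping the reserved arc uncovered.
\item Join the other corners of all active poles into one path, the \emph{spine}.
\item Join the corners of the passive poles into two paths, the \emph{rails}. Both rails visit all passive poles, in the same order.
\end{itemize}
All degrees are $O(\rho t)$. Add further edge-disjoint triangles until there are exactly $\lfloor\tau t^2\rfloor$ forward and equally many backward triangles, counting the reserved ones. Here $\tau$ is a fixed multiple of $\rho$. The result is a \emph{block}, and its packing is open.

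Take a prime $p=(1+o(1))N/t$. Arrange $V$ at random in columns of $\mathbb F_p^2$, each column within one class and all but three columns full. A non-vertical line meets $V_i$ in $t|V_i|/N+O(1)$ vertices, and each pair from different classes is on exactly one such line. With high probability only $o(N)$ of these lines through any vertex contain a dirty pair. On each remaining non-vertical line place a block, by an independent uniformly random bijection respecting the classes.

Call an arc \emph{taken} if it is covered or reserved. An arc between $V_i$ and $V_j$ on one of these lines is taken with probability $(1\pm\xi)\tau_{ij}$, where $\tau_{ij}=\tau N^2/(|V_i||V_j|)$. Define new weights $\omega'$ on the weighted triangles with no taken arc. First subtract $\tau N^2/(|V_1||V_2||V_3|)$ if the triangle is crossing; this is at most $\omega/2$ for small $\rho$. Then divide by $1-\tau_{ij}$ for each of its arcs between distinct classes $V_i,V_j$. With high probability the following hold.
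\begin{itemize}
\item[(P1)] The forward reserve and the backward reserve have densities $\Omega(\rho)$ and satisfy the neighbourhood condition of Theorem~\ref{design} with error $\xi$. Any arc avoiding $V_i$ forms $\Omega(\rho^2N)$ triangles with two reserved arcs at a vertex of $V_i$.
\item[(P2)] Every arc has $\omega'$-weight at most $1+\xi$. At each vertex all but $\xi N$ untaken arcs have $\omega'$-weight at least $1-\xi$.
\item[(P3)] Suppose $\Omega(N^2)$ uncovered arcs inside $V_i$ are allowed an apex in $V_j$. Let $c\in V_j$ and $c'\in V\setminus V_i$ be distinct. Consider the triangles with apex $c$ whose inner arc lies in $V_i$ and forms a triangle with two reserved arcs at $c'$. Their total $\omega'$-weight is $\Omega(\rho^2N)$.
\item[(P4)] Each vertex is incident with $O(N/t)$ end edges of spines and rails.
\end{itemize}
Indeed, each statement concerns polynomially many sums. In almost all terms of a sum the relevant pairs lie on distinct lines, which gives the expectation. A sum depends on $O(N)$ lines, and each line affects an $O_t(1/N)$ fraction of it. The bounded differences inequality therefore gives an exponentially small failure probability.

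Order each class, with $v_0$ last in its class. For every two consecutive vertices $u,v$ add seven switches, indexed by $\mathbb Z_7$, as follows. Switches $j$ and $j+i$ share one vertex of $V_i$, for $i=1,2,3$, except that one shared vertex is replaced by $u$ in one switch and by $v$ in the other. All their poles are passive. Toggling all seven toggles an odd number of poles exactly at $u$ and $v$.

At each vertex, join all spines into one. Also join the rails and the new poles into a single pair of rails, again in a common order. By (P4) all this uses $\xi N$ edges at each vertex, and we choose them clean and untaken. Give weight zero to the triangles that meet newly covered arcs. Properties (P1)--(P3) persist.

\emph{Covering most arcs.}
Give every path in every link an independent uniform \emph{level} in $\{1,\dots,t\}$. Call a weighted triangle \emph{increasing} if each of its corners leads from a path of some level to a path of the next level. Any arc-disjoint set of increasing triangles keeps the packing open on $V$.

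Keep each increasing triangle with probability $\lambda N\omega'$, for a small constant $\lambda$. The kept triangles form a 3-uniform hypergraph on the untaken arcs, with bounded codegrees. A triangle is increasing with probability $(t-1)^3/t^6$, unless one of its corners leads from a path to itself. Each vertex is in only $O(N)$ triangles of the latter kind.

We use bounded differences again, conditioning on the two levels of an arc when estimating its degree. With high probability all degrees are at most $\Delta=(1+\xi)\lambda N/t^3$. Also, the triangles at any vertex, and each family in (P3), contribute $(1\pm\xi)\Delta$ hyperedges per unit of weight. Add the matching given by Theorem~\ref{nibble}. It leaves at most $\xi N$ untaken arcs at each vertex, and it contains $\Omega(\rho^2N)$ triangles of each family in (P3).

By (P1), we can cover each remaining untaken arc by an allowed triangle with two reserved arcs. Choosing a least used third vertex each time consumes $\xi N$ reserved arcs per vertex. Since the reserve was a union of crossing triangles, now $|\iota|\le\xi N$.

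\emph{Balancing.}
A \emph{move} from $c$ to $c'$ takes a matching triangle as in (P3) and changes its apex to $c'$. It then covers the two released arcs by crossing triangles, each with two reserved arcs. If $c,c'$ lie in the same class, this transfers one unit of $\iota$ between them and changes no other value. The direction of the transfer depends only on $i$ and $j$, so interchanging $c$ and $c'$ reverses it.

In case (b), moves within the classes that occur as labels make $\iota$ vanish. In case (a), let $x_i$ count the uncovered arcs from $V_i$ to $V_{i+1}$. The uncovered arcs form an Eulerian digraph, so there are $x_i-y$ from $V_{i+1}$ to $V_i$ for a common $y$. Hence $3$ divides $x_1+x_2+x_3$. Moves between classes transfer units between $x_1$ and $x_2$, using arcs inside $V_2$, and between $x_2$ and $x_3$, using arcs inside $V_3$. Equalise the $x_i$ by such moves, spread evenly over the apexes. Then $\iota$ sums to zero on each class, and we continue as in (b).

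In each round of moves, a vertex plays the role of $c$ or $c'$ at most $\xi N$ times. We avoid inner arcs with an end already used $\sqrt\xi N$ times. This and the earlier choices exclude only $O(\sqrt\xi N)$ of the $\Omega(\rho^2N)$ candidates. So all moves can be made, and an arbitrarily small fraction of the reserve at each vertex is consumed.

\emph{Merging the links.}
Consider a hexagon alternating between $V_{i+1}$ and $V_{i+2}$, together with two vertices of $V_i$ joined to all of it. Its forward arcs have two triangle decompositions. They differ by a 3-cycle of corners at each of the two added vertices, and by a transposition at each vertex of the hexagon. So changing the decomposition changes the parity of the number of link cycles in $V_{i+1}$ and in $V_{i+2}$, but not in $V_i$. By (P1) we can set aside two disjoint such graphs, for $i=1,2$, in the unused forward reserve.

The remaining forward arcs satisfy the hypotheses of Theorem~\ref{design}, because $\iota=0$. So do the remaining backward arcs. Decompose both sets. Then decompose the two graphs set aside so that, in each class not containing $v_0$, the number of link cycles has the parity of the number of vertices.

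The triangles without reserved arcs are open on $V$, and every other triangle has at least two reserved arcs. Hence every cycle in the link of $v\in V$ contains a reserved edge. It therefore contains a corner of an active pole whose other corner is on the spine. For each cycle not containing the spine, toggle one such switch. Do this for all $v$.

The active poles merge the link of $v$ into one cycle. The passive poles exchange the ends of the two rails if an odd number of them is toggled, and otherwise do not affect the number of cycles. So $v$ has two cycles in the first case and one in the second. Each switch has two vertices in every class, so the parities fixed above are preserved. Finally, use the groups of seven switches to move all second cycles along each class. They cancel in pairs, and at most one remains, at $v_0$.
\end{proof}

\section{Proofs}

We first find weights for case (a) of Lemma~\ref{complete}.

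\begin{lemma}\label{frac}
Suppose that $N-2a=\Omega(N)$, that $a+b\le N/2+o(N)$, and that $\Omega(N)$ vertices lie outside the four largest parts. Then all copies of $K_3$ in $G$ can be given weights $\Theta(1/N)$ with total $1$ on every edge.
\end{lemma}

\begin{proof}
Let $n_1\ge n_2\ge\cdots$ be positive reals with sum 1. Suppose that $n_1\le\frac12-\delta$, $n_1+n_2\le\frac12+o(1)$ and $\sum_{i\ge5}n_i\ge\delta$, for a fixed $\delta>0$. We claim that the edge weights $n_in_j$ are a non-negative combination of copies of $K_3$. By Farkas' lemma it suffices to prove $Y(n):=\sum_{i<j}y_{ij}n_in_j\ge0$ whenever $y\ge-1$ has non-negative sum on every $K_3$.

If $Y(n)<0$, scale $y$ up until some $y_{ij}=-1$, say with $n_i\ge n_j$. Replace $(n_i,n_j)$ by $(n_i-n_j,0)$ to obtain $n'$. Since $y_{il}+y_{jl}\ge1$ for all other $l$,
\[
Y(n)\ge Y(n')+n_j\sum_{l\ne i,j}n_l-n_in_j=Y(n')+\tfrac14\bigl(q(n)-q(n')\bigr).
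\]
By induction it is enough to show $q(x)\le q(n)$ for every $x$ obtained from $n$ by such steps. Write $x_i=(1-\theta_i)n_i$, $\theta=\sum n_i\theta_i$ and $\chi(z)=2z-z^2$. We need
\[
D:=\tfrac14\chi(\theta)-\sum n_i^2\chi(\theta_i)\ge0 .
\]
Each step removes equal amounts from two coordinates and empties one of them. So $n_i\theta_i\le\theta/2$ for all $i$, and the coordinates with $\theta_i=1$ have total size at least $\theta/2$. Hence $\sum n_i^2\chi(\theta_i)\le\theta^2/2+n_1\theta$, which gives $D\ge0$ for $\theta\le\delta$.

Let $\theta>\delta$. If $n_1\le\frac14+o(1)$, use the identity
\[
D=\sum n_i\Bigl(\tfrac14(\theta_i-\theta)^2+\bigl(\tfrac14-n_i\bigr)\chi(\theta_i)\Bigr).
\]
The first four terms are at least $-o(1)$. For $i\ge5$ we have $n_i\le\frac15$, so the bracket is $\Omega(1)$. Thus $D>0$.

If $n_1\ge\frac14+\Omega(1)$, put $\beta=\frac12-n_1$, $\gamma=\beta/(1-n_1)$, $u=n_1\theta_1$ and $v=\theta-u\ge u$. By concavity, $\sum_{i\ge2}n_i^2\chi(\theta_i)\le2\beta v-\gamma v^2+o(1)$. Also $n_1-\beta=(1-3\gamma)(1-n_1)\ge(1-3\gamma)v$. Therefore
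\begin{align*}
D+o(1)&\ge(n_1-\beta)(v-u)+u^2+\gamma v^2-\tfrac14(u+v)^2\\
&\ge\tfrac34(1-3\gamma)(v-u)^2+\tfrac14\gamma(v-3u)^2=\Omega(1),
\end{align*}
since $\gamma$ is bounded away from $0$ and $\frac13$. This proves the claim. As it holds for every sequence, the term $o(1)$ in its hypothesis may be replaced by a small constant depending on $\delta$.

Return to $G$. Fix a small $\varepsilon>0$, and put $p_v=n_v/N$ and $\lambda_v=1+\varepsilon p_v$. Merge the parts smaller than $\varepsilon^2N$ into groups of size at most $2\varepsilon^2N$, at most one of them smaller than $\varepsilon^2N$. Every other part is its own group.

Apply the claim to the $\lambda$-masses of the groups, and distribute the result in proportion to $\lambda_u\lambda_v\lambda_w$. This gives weights $O_\varepsilon(1/N)$ with total $\lambda_u\lambda_v$ on each edge $uv$ between groups. Add $\varepsilon/N$ to every copy of $K_3$. The total on such an edge becomes $1+\varepsilon+\varepsilon^2p_up_v$. For each edge inside a group, spread its shortfall from $1+\varepsilon$ evenly over the copies of $K_3$ containing it. Now every edge has total $1+\varepsilon+O(\varepsilon^2)$.

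We remove the error with an edge gadget as in \cite{BKLMO}. In a $K_5$ containing an edge $uv$, give weight $-\frac16$ to the triples with exactly one of $u,v$, and $\frac13$ to the others. The total is 1 on $uv$ and 0 on the other edges. Every edge of $G$ lies in $\Omega(N^3)$ copies of $K_5$, and we average its correction over them. Each weight changes by $O(\varepsilon^2/N)$, so it stays above $\varepsilon/(2N)$. Finally divide by $1+\varepsilon$.
\end{proof}

The next proposition is the inductive step. Call $G$ \emph{critical} if $k\ge5$, $a=b$ and $r\le a+1$.

\begin{proposition}\label{step}
There is a constant $C_0$ with the following property. Let $N-a\ge C_0$, $s\ge0$ and $s\equiv e\pmod3$. Suppose that $N\ge2a+2b$, or that $R$ has a $d$-cover of cost at most $s-b(a-r)$. Put $s^*=s+3$ if $G$ is critical and $s^*=s$ otherwise. Then for every root $G$ has a proper scheme of surplus at most $s^*$, and
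\[
g(G)\le\lceil(2e-6N+12+s^*)/12\rceil .
\]
\end{proposition}

\begin{proof}
Let $H=G-A$ and $m=N-2a$. For $v\in H$ put $h_v=m-n_v=\deg_H(v)-a$, and define the integer $M=(s+\sum_{v\in H}h_v)/3$. Since $m-b=r-a$, the hypothesis says that $m\ge2b$ or that $R$ has a $d$-cover with at most $M$ pieces.

We build a proper scheme of some surplus $s'\le s^*$. If $s'$ is odd, we also build a scheme of surplus $s'+3$. In that case $2e+s'\equiv3\pmod6$, so adding 3 does not affect the rounding. The genus bound then follows from Lemma~\ref{genus}.

We may assume $m\ge-3$, by the diamond sum of Bouchet \cite{B}. Indeed, for $m\le0$ the least possible $s$ is $an-2e(H)$, where $n=N-a$. Take a quadrangular embedding of $K_{6,n}$ \cite{R}. In each face add the diagonal between the two vertices on the side of size $n$, and delete one of the other six vertices. In a scheme for $G$, delete a vertex of $A$ that is neither the root nor on the deleted edge. Virtual edges will avoid $A$ when $m\le0$, so both holes are bounded by $n$-cycles, and we glue along them. This adds $4$ to $a$ and $4n$ to the surplus, as required.

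Two simple operations will be used repeatedly.

First, suppose each vertex of a set $X$ is to receive a prescribed number of virtual edges, its \emph{deficiency}. Suppose these numbers are $O(|X|)$, differ by at most one, and are at most 1 if $|X|=1$. If their sum is odd, set aside one unit from a largest number. The rest are the degrees of a union of complete graphs and one simple graph on $X$. Adding these edges is called \emph{padding} $X$.

Second, let a set of arcs have bounded multiplicities and maximum degree at most $0.9|X|$. By Vizing's theorem it has a colouring by $X$ in which arcs sharing a vertex get different colours. Exchanges along alternating paths make it \emph{equitable}, meaning that the colour classes differ in size by at most one. We use the colours as apexes.

Consider now a sequence of counterexamples with $N-a\to\infty$ and $m\ge-3$.

\medskip
\emph{The case when Lemma~\ref{frac} applies.}
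Let $s'\le2$ be the residue of $e$ modulo 3, or use $s'+3$ for the second scheme. Add the required number of disjoint virtual edges, parallel to existing ones, and delete an edge if the surplus is odd. The number of edges is now divisible by 3. Group the parts into five unions $U_1,\dots,U_5$ of linear size. Apply Lemma~\ref{complete}(a) with classes $U_1$, $U_2\cup U_3$ and $U_4\cup U_5$, giving both orientations of each $K_3$ its weight from Lemma~\ref{frac}.

From now on assume that Lemma~\ref{frac} does not apply.

\medskip
\emph{The case when $m\le0$, $r=o(N)$ or $b=o(N)$.}
Here $|m|=o(N)$. We find an open packing of at most $M$ triangles in $H$, with at least $h_v$ and at most $o(N)$ triangles at each $v$. The deficiency of $v$ is this number minus $h_v$, so the deficiencies sum to some $s'\le s$. We realise them, except for at most one unit, by virtual edges of bounded multiplicity. Each vertex of $H$ will be joined by exactly one edge to all but $o(N)$ others.

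If $m\le0$, take no triangles, extend $H$ to a complete graph, and pad $V(H)$.

If $m\ge1$ and $r=o(N)$, take the cover from Lemma~\ref{exchange}. Give its arcs apexes in $B$ by an equitable colouring. Pad each part, and join the units set aside in pairs.

Now let $m\ge1$ and $b=o(N)$. Temporarily allow pieces with no vertex or one vertex, and use exactly $M$ pieces. We make every load equal to $\max(h_v,0)$. If $m\ge2b$, start with all pieces empty. Otherwise start with the given cover and remove overloaded vertices from pieces; only vertices of $B$ can then be short.

Suppose $z$ is short. Then all demands are positive, so some piece $\pi$ has fewer than three vertices. If there is an empty piece, put $z$ in it. Otherwise call two vertices \emph{close} if they share a part or a piece. At most $2m$ vertices are close to any vertex, and at most $3mh_z$ pieces contain a vertex close to $z$.

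On the other hand, $\Omega(Nh_z)$ pieces contain a vertex $w$ close to no vertex of $\pi$. For $m<2b$ this holds because each vertex of $R$ has load at least $h_z$. For $m\ge2b$ it holds because all $M\ge(N-a)m/6$ pieces are non-empty. So one of these pieces contains no vertex close to $z$. Move its vertex $w$ to $\pi$, and put $z$ in the place of $w$. All new edges were unused, so the triangles stay open. Repeat until no vertex is short.

Discard the empty pieces. Pad the parts with negative demands, and join the units set aside in pairs. There are $o(N^2)$ vacant places in the pieces. Fill them two at a time by distinct, least used vertices, using only unused edges. Choose the two so that no virtual edge joins them yet, and add such an edge. A last vacant place is paired in the same way with a unit set aside, if one remains.

In all three subcases, if one unit remains at a vertex $u$, delete an edge from $u$ to $A$. Add a formal loop at $u$. The uncovered arcs on $V(H)$ then form an $a$-regular digraph. Let $V_1=A$, let $V_2,V_3$ be two halves of $V(H)$, and label all inner arcs by $A$. By K\"onig's theorem the digraph splits into $a$ one-regular spanning subdigraphs. Use the vertices of $A$ as their third vertices, the loop accounting for the deleted edge. This covers all arcs by allowed triangles, so the labels are balanced. Lemma~\ref{complete}(b) applies with all weights $1/a$.

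For surplus $s'+3$, delete no edge. Instead add a triangle $xyz$ of free, possibly virtual, edges on $V(H)\setminus\{u\}$, and add virtual edges $ux$ and $yz$.

\medskip
\emph{The case when $m\ge1$ and $b,r=\Omega(N)$.}
There are five steps.

\emph{1. The cover.}
We choose a cover with at most $M$ pieces that satisfies (ii) and (iii) of Lemma~\ref{exchange}. Let $F$ be its set of arc pieces, with out- and in-degrees $\beta^+,\beta^-$. We require $b-\beta^\pm(v)=\Omega(N)$ outside a set $S$ of $o(N)$ vertices, and $(b-\beta^\pm(v))/|S|\to\infty$ on $S$.

If $2b-m=\Omega(N)$, Lemma~\ref{exchange} gives this with $S=\emptyset$. Otherwise the four largest parts $A,B,P,Q$ all have size $(\frac14+o(1))N$. Let $S$ be the set of remaining vertices.

Suppose $a-n_4>|S|^{2/3}N^{1/3}$. Then $2b-m\ge a-n_4-|S|$ is positive and much larger than $|S|$. So Lemma~\ref{exchange} applies and gives the bound on $S$. By (i) and (ii), loads in $P\cup Q$ are at most $(1+o(1))b$, which gives the bound there.

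Suppose instead that $a-n_4\le|S|^{2/3}N^{1/3}$. We construct the cover directly. Write
\[
3t+j=\sum_{v\in R}h_v-2b(m-b)=\sum_{v\in R}(b-n_v)+(r-2b)(m-b)=(2+o(1))b|S|,
\]
where $0\le j\le2$. Choose greedily $t$ edge-disjoint triangles directed $S\to P\to Q\to S$, with $(\frac23+o(1))b$ at each vertex of $S$. Meet the remaining demand of each vertex of $S$ by $(\frac23+o(1))b$ arcs from $P$ and $(\frac23+o(1))b$ arcs to $Q$.

The total demands of $P$ and $Q$ differ by $o(b|S|)$, and are equal if $S=\emptyset$. So we can choose these arcs to leave totals differing by at most one. Raise one demand, if necessary, to make the totals equal. Take an almost regular set of half of the arcs from $P$ to $Q$, omitting those in triangles. All remaining demands are $(\frac12+o(1))b$, and arcs from $Q$ to $P$ meet them by the Gale--Ryser theorem. We obtain $|F|=b(m-b)+\lceil j/2\rceil$, and $\lceil\sum_{v\in H}h_v/3\rceil\le M$ pieces in all.

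If $|F|=\Omega(N^2)$, put $W=S$. If $|F|=o(N^2)$, then $m\le b+o(N)$ by (iii), and $S=\emptyset$. In this case let $\eta\to0$ slowly, with $|F|\le\eta^3N^2$, and let $W$ be the set of vertices meeting at least $\eta N$ arcs of $F$. Then $|W|\le2\eta^2N$.

\emph{2. Labels.}
Give each $v\in R$ deficiency equal to its load minus $h_v$, which is at most $n_v$. Pad the parts of $R$, and join the units set aside in pairs.

An \emph{extra} edge is a virtual edge in $R-W$, avoiding the remaining unit if there is one, with one of its arcs added to $F$. Add one extra edge if $G$ is critical, and one more when building the scheme of surplus $s'+3$.

Split $|F|$ equitably into numbers $p(z)$, $z\in B$. Pad $B$ with deficiencies $p(z)-(m-b)\ge0$. If units remain in both $R$ and $B$, join them by a virtual edge, called the \emph{special} edge. If just one remains, put a formal loop there. Giving this loop an apex $c$ will mean deleting the edge from its vertex to $c$. The surplus is at most $3M-\sum_{v\in H}h_v=s$, plus 3 for each extra edge.

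Use the classes $A$, $B$, $V(R)$ in this order, and start with the triangles of the cover. Label $F$ by $B$. Label by $A$ all other uncovered inner arcs, the loop, and the arcs of the special edge. Let $F'$ consist of the arcs labelled $A$ that meet $R$, and let $\alpha^\pm$ be its degrees. A vertex $v\in R$ has $d+\beta^+(v)+\beta^-(v)$ labelled arcs in each direction, so
\begin{equation}\label{alpha}
\alpha^\pm(v)=d+\beta^\mp(v).
\end{equation}

Once all labelled arcs have apexes, $v$ has $b-\beta^+(v)=a-\alpha^-(v)$ uncovered forward arcs in each direction. A vertex $z\in B$ has $r-p(z)$ entering it, and equally many leaving it if it is the apex of $p(z)$ arcs. So the labels are balanced.

\emph{3. Sparse labels.}
If $|F|=o(N^2)$, we now give all arcs of $F$ apexes, equitably and keeping the packing open. If also only $o(N^2)$ arcs are labelled $A$, then $d=o(N)$, and we next do the same for the arcs of $F'$ within $R$.

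Let $Y$ be the set of arcs in question and $X$ its label. The in- and out-degrees of $Y$ are at most $(\frac12+o(1))|X|$, and they are $o(N)$ outside $W$. For each $w$ of degree at least $0.9|X|$, form a \emph{bundle} of at most $|X|$ arcs, containing all but $o(N)$ arcs of $Y$ between $w$ and $R-W$. Colour the arcs outside the bundles equitably, treating a loop as a pendant edge. Allot to each bundle in turn as many distinct colours as it has arcs, always taking the least used ones. The totals remain equitable.

Consider the bundle of $w$. Only $o(N)$ of its colours already appear at $w$, each on one arc. Give each such colour a bundle arc of the opposite direction, whose other end has a free edge to that colour, and which closes no cycle at $w$. There are at least $0.39|X|$ choices. The remaining arcs and colours can be matched by Hall's theorem, as each is incompatible with only $o(N)$ others. A loop at $w$ is included in the bundle and matched in this last stage.

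For $Y=F$, permute $B$ so that each $z$ is used $p(z)$ times. For $Y=F'$, also colour the arcs within $B$ equitably by $A$. By balance, the sizes of these two families differ by $a(r-b)$. So we can permute the second colouring to make the difference $r-b$ at every apex, and then $\iota=0$ on $A$.

Step 4 needs a free edge from each $w\in W$ to $A\cup B$. This can fail only if we have coloured $F'$ and $w$ meets at least $b$ arcs of $F$. For each such $w$, choose a different arc $e_w\in F'$ within $R$ that misses $w$ and has an end outside $W$. Move $e_w$ to the bundle of $w$, which has $(1-o(1))a$ arcs. Colour the arcs $e_w$ before the other bundle arcs. Give $e_w$ an allotted colour that is absent at its ends and at $w$, and not given to another such arc. The edge from $w$ to this colour stays free.

If $|W|\ge2$, we can take $e_w$ at another vertex of $W$. So suppose that $W=\{w\}$ and $e_w$ does not exist. Then $|F|+dr\le(1+o(1))a$, which forces $d=0$ and $r=m\le b+1$. There is no extra edge, so $G$ is not critical and $k\le4$. The minimal cover is then an orientation of $R$, and $\deg_R(w)\ge b$ gives $G=K_{b,b,b,1}$. For this graph, direct all of $F$ out of $w$, and colour $F$ and $F'$ bijectively.

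\emph{4. The links of $W$.}
We complete these links directly. Throughout, each vertex outside $W$ lies in at most $\mu$ dirty pairs, where $\mu=O(|W|)$ if $W=S$ and $\mu=o(N)$ otherwise. So $(b-\beta^\pm(w))/\mu\to\infty$, except in the construction for $K_{b,b,b,1}$ just given.

Give the loop an apex if it has none. Then treat the labelled arcs at $W$ that still lack apexes, starting with those inside $W$, for which we use two free edges. For any other arc between $w\in W$ and $u$, (\ref{alpha}) shows that at least $\min_\pm(b-\beta^\pm(w))$ apexes have the required arc at $w$ uncovered. Choose one that has a free edge to $u$, closes no cycle at $w$, and spares a fixed free edge from $w$ to $A\cup B$.

Now $b-\beta^+(w)$ paths in the link of $w$ end in $B$, and equally many start in $A$. Likewise $b-\beta^-(w)$ end in $A$, and equally many start in $B$. By Hall's theorem we can connect them by forward and backward triangles through free edges between $A$ and $B$. Choose these triangles so that the link has as few cycles as possible.

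Suppose that the new forward corners lie on several cycles. Take one on a cycle containing at most half of them. It can be exchanged with a forward corner on another cycle, since at most $2\mu$ exchanges involve a dirty pair. This merges two cycles, a contradiction. The same holds for backward corners. The free edge at $w$ lies between corners of both kinds, so the link is one cycle. For $K_{b,b,b,1}$ only one kind occurs, with the same conclusion. No edge between $A$ and $B$ is used twice, as that would give a cycle of length two. So the packing stays open outside $W$.

Suppose the root lies in $W$ and parity forbids exactly $N$ link cycles. Then make one more exchange at the root, through unused edges, to split its link in two. With the root in $W$, parity now prevents any further second cycle.

\emph{5. Completion.}
Take the classes $A$, $B$ and $V(R)\setminus W$. Give weight $1/b$ or $1/a$ to a triangle with an inner arc and its apex in $B$ or $A$ respectively. Give a forward or backward triangle through $v\in R$ weight $(b-\beta^+(v))/ab$ or $(b-\beta^-(v))/ab$ respectively.

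Inner arcs have total $1+o(1)$, and by (\ref{alpha}) so do clean arcs at $R$. A clean arc between $A$ and $z\in B$ has total
\[
\frac{r-|F|/b}{a}+\frac{p(z)-(m-b)}{a}+o(1)=1+o(1).
\]
Lemma~\ref{complete}(b) now gives the scheme. It is proper, because virtual edges avoid $A$ and the extra edges avoid the special edge. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The lower bound is Lemma~\ref{lower}.

\emph{The general upper bound.}
We show by induction on $N$ that, for a large constant $C_1$ and every part $X$, the graph $G-X$ has an $|X|$-cover of cost at most $\sigma(G)+C_1N$. We also show that $g(G)\le L(G)+C_1N$.

If $N-a<C_0$, any orientation of $G-X$ is a cover of cost $e\le C_0N$, and $g(G)\le e$. Otherwise it suffices to apply Proposition~\ref{step} with $s^*\le\sigma(G)+C_1N$, followed by Lemma~\ref{extract}. This is immediate if $N\ge2a+2b$. If $d\ge1$, the induction hypothesis for $G'$ supplies a $d$-cover of $R$ of cost at most $\sigma(G')+C_1(N-2b)$, which is enough.

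Let $d=0$, and let $R_1$ be $R$ with one more part of size one. Sorting and differencing do not increase the $\ell_1$ distance between size vectors. So (\ref{closed}) gives $\sigma(R_1)\le\sigma(R)+O(N)$. Take the 1-cover of $R$ given by induction. Every vertex that is short for $d=0$ has an unused outgoing arc, so at most $r$ more arcs give a 0-cover. Its cost is at most
\[
\sigma(G')+C_1(r+1)+O(N),
\]
with an absolute implicit constant. If $N<2a+2b$, then $r<N/2$, and this is enough for large $C_1$.

Note that in every case $R$ has a $d$-cover of cost at most $\sigma(G')+2C_1N$.

\emph{Tame graphs.}
Take $C\ge\max(C_0,2C_1)$. Let $s(G)$ be the least integer that is at least $\sigma(G)$ and congruent to $e$ modulo 3. Replacing $\sigma(G)$ by $s(G)$ does not change $L(G)$. A tame graph is not critical, so it suffices to check the hypothesis of Proposition~\ref{step} with $s=s(G)$.

Under (T1) use Lemma~\ref{base}. Under (T2) there is nothing to check, and under (T3) use the cover just noted. Under (T4), induction and Lemma~\ref{extract} give a $d$-cover of $R$ of cost at most $s(G')$. Since $e(G)-e(G')=ab+2br\equiv b(a-r)\pmod3$, we have $s(G')\le s(G)-b(a-r)$, as required.
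\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The hypothesis of (a) gives $a>b\ge C$ and is inherited by $G'$. So $G$ is tame by (T4) and (T1). For fixed $k$, the excluded size vectors lie on boundedly many hyperplanes. In (b), Proposition~\ref{step} applies with $s\le2$. Part (c) follows from (T1) and the calculation in Section~\ref{few}.
\end{proof}

\end{document}
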